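# Stable fluctuations around the deterministic KPZ limit of directed polymers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chatterjee proved that, for $d\ge3$ and in the $L^2$ regime, local averages of the directed polymer surface converge to a solution of the deterministic KPZ equation. We extend this to the whole weak disorder phase, including the critical point. Between the $L^2$ threshold and the critical point we also identify the second-order term: it solves the linearized KPZ equation driven by a spectrally positive stable noise. Previously only the fluctuation exponent was known there. The main ingredient is an exact tail asymptotic for the limiting partition function.

## 1. Introduction

We use the setting of [Ch]. Let $d\ge3$. Let $\xi_{k,y}$ be i.i.d. and non-constant, each a Lipschitz function of a standard Gaussian variable, and put $m(\beta)=\mathbb Ee^{\beta\xi}$. For $\beta>0$ and Lipschitz $g:\mathbb R^d\to\mathbb R$, set
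$$f_\varepsilon(n,y)=\frac1\beta\log\sum_{q}\exp\Big(\beta g(\varepsilon q_0)+\beta\sum_{k=1}^n\xi_{k,q_k}\Big),$$
where the sum is over nearest-neighbour paths with $q_n=y$.

Let $W_n$ be the partition function for $g=0$, normalized to have mean one. After time reversal it is a martingale, with limit $W$. Let $\beta_0$ be the threshold for $L^2$-boundedness, and $\beta_c$ the threshold for *weak disorder*, which means $W>0$ a.s. It is known that $\beta_0<\beta_c$ whenever $\beta_0<\infty$ (Birkner–Sun, Berger–Toninelli; see [JN, Theorem A]). Define
$$p=\sup\{q:\sup_n\mathbb EW_n^q<\infty\},\qquad \gamma=d-\frac{d+2}{p},\qquad \eta_\beta=\lim_n\mathbb E\log W_n .$$
With $t_\varepsilon=\lfloor t/\varepsilon^2\rfloor$ and $x_\varepsilon=\lfloor x/\varepsilon\rfloor$, let
$$f^{(\varepsilon)}(t,x)=f_\varepsilon(t_\varepsilon,x_\varepsilon)-\frac{t_\varepsilon}\beta\log(2d\,m(\beta))-\frac{\eta_\beta}\beta .$$
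Given $1\ll r_\varepsilon\ll\varepsilon^{-1}$, define $\tilde f^{(\varepsilon)}(t,x)$ in the same way, with $f_\varepsilon(t_\varepsilon,\cdot)$ averaged over the lattice ball of radius $r_\varepsilon$ about $x_\varepsilon$. Finally, let $\mathsf P_s=e^{s\Delta/2d}$ and $h(t,\cdot)=\beta^{-1}\log\mathsf P_te^{\beta g}$. Then $\partial_th=\frac1{2d}\Delta h+\frac\beta{2d}|\nabla h|^2$.

### Previous results

- Chatterjee [Ch] proved that $\tilde f^{(\varepsilon)}(t,x)\to h(t,x)$ in $L^2$ for $\beta<\beta_0$. He asked whether this holds up to $\beta_c$, and whether the error has a non-degenerate limit law after rescaling. Tao [T] proved an analogue in $d=2$.
- Macroscopic laws of large numbers for the partition function are known throughout weak disorder [CNN, J1]. Junk and Nakajima [JN] note that the same argument applies to its logarithm when $g=0$.
- For $\beta<\beta_0$, the macroscopic fluctuations are Gaussian [LZ, CNN].
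- For $\beta_0<\beta\le\beta_c$ and $g=0$, the macroscopic fluctuations of the partition function have size $\varepsilon^{\gamma+o(1)}$ [J1, JL2]. When $p>1+2/d$, the logarithm has the same fluctuations [JN]. The exact order and the existence of a limit are left open in [JL2, JN], and a limit driven by Lévy noise is conjectured in [JN].
- Junk and Lacoin [JL2] proved that $\mathbb P(W>u)\asymp u^{-p}$.

### New results

Fix $t>0$ and $x\in\mathbb R^d$.

**Theorem 1.** *If $\beta\le\beta_c$, then $\eta_\beta$ is finite and $\tilde f^{(\varepsilon)}(t,x)\to h(t,x)$ in $L^k$ for every $k<\infty$. If $\beta>\beta_c$ and $\eta_\beta$ is replaced by any finite constant, then $\tilde f^{(\varepsilon)}(t,x)\to-\infty$ in probability.*

For $1<p<2$ and $c_*>0$, let $\Lambda$ be the centred, spectrally positive $p$-stable white noise on $(0,\infty)\times\mathbb R^d$ with
$$\log\mathbb E\,e^{-\int\Phi\,d\Lambda}=c_*\int\Phi^p\qquad(0\le\Phi\in L^p).$$

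**Theorem 2 (main theorem).** *Let $\beta_0<\beta<\beta_c$. Then $1+2/d<p<2$, and the following hold for a constant $c_*\in(0,\infty)$ depending only on $d$, $\beta$ and the law of $\xi$.*

*(a) Let $\chi$ be the uniform probability density on the unit ball. For every choice of $1\ll r_\varepsilon\ll\varepsilon^{-1}$,*
$$r_\varepsilon^{\gamma}\big(\tilde f^{(\varepsilon)}(t,x)-\mathbb E\tilde f^{(\varepsilon)}(t,x)\big)\Rightarrow\frac1\beta\int_0^\infty\!\!\int\mathsf P_s\chi(z)\,\Lambda(ds,dz).$$
*If $\varepsilon r_\varepsilon^{1+\gamma}\to0$, the expectation can be replaced by $h(t,x)$.*

*(b) Jointly for finitely many $\phi\in C_c(\mathbb R^d)$,*
$$\varepsilon^{-\gamma}\!\int\big(f^{(\varepsilon)}-\mathbb Ef^{(\varepsilon)}\big)(t,z)\,\phi(z)\,dz\Rightarrow\frac1\beta\int_0^t\!\!\int e^{\beta h(s,z)}\,\mathsf P_{t-s}\big(\phi e^{-\beta h(t,\cdot)}\big)(z)\,\Lambda(ds,dz).$$
*If $\gamma<1$, which always holds for $d=3,4$, then $\mathbb Ef^{(\varepsilon)}$ can be replaced by $h$.*

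The limit in (b) is $\langle\mathcal U(t),\phi\rangle$, where $\mathcal U$ is the mild solution of
$$\partial_t\mathcal U=\tfrac1{2d}\Delta\mathcal U+\tfrac\beta d\nabla h\cdot\nabla\mathcal U+\tfrac1\beta\dot\Lambda,\qquad\mathcal U(0)=0 .$$
Proposition 5.1 gives the corresponding limit for the partition function itself.

**Theorem 3.** *If $\beta_0<\beta\le\beta_c$, then $u^p\,\mathbb P(W>u)$ converges to a positive finite limit as $u\to\infty$.*

Theorem 1 follows fairly quickly from recent integrability results. The main contributions are Theorems 2 and 3. We do not treat fluctuations at the endpoints $\beta_0$ and $\beta_c$.

## 2. Preliminaries and proof of Theorem 1

### Notation

Let $\omega_{k,y}$, for $k\ge0$ and $y\in\mathbb Z^d$, be i.i.d. copies of $\omega=e^{\beta\xi}/m(\beta)$. Put $v=\operatorname{Var}\omega$ and $\mathcal F_k=\sigma(\omega_{j,\cdot}:j<k)$. The variable $\omega$ has all positive and negative moments. Its support is an interval with $1$ in its interior.

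Let $S$ be simple random walk, with expectation $\mathbf E$ and transition operator $P$. Set
$$Z_n^b(y)=\mathbf E_y\Big[b(S_n)\prod_{k<n}\omega_{k,S_k}\Big],\qquad W_n(y)=Z_n^1(y),\qquad W(y)=\lim_n W_n(y).$$
We often omit the argument $y$. An argument $(k,y)$ means that the path starts from $y$ at time $k$, with the same terminal time. A bar means that the weight of the starting site is omitted. Thus $\bar W(k,y)=W(k,y)/\omega_{k,y}$ depends only on times after $k$.

We write $\|\cdot\|_q$ for norms of random variables and $|\cdot|_q$ for $\ell^q(\mathbb Z^d)$ norms, with $|\mu|=|\mu|_1$. The unit mass at $y$ is $\mathbf e_y$, and $B_r$ is the lattice ball of radius $r$ about $0$.

For $\mu\in\ell^1_+$, define a Markov chain, with law $\mathbb P_\mu$, by
$$\mu_0=\mu,\qquad\mu_{k+1}=P(\omega_{k,\cdot}\,\mu_k).$$
Its mass $M_k=|\mu_k|=\langle\mu,W_k\rangle$ is a martingale. The next increment has conditional variance $v|\mu_k|_2^2$.

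### Results used from the literature

The cited papers omit the starting weight and include the terminal one. This does not affect the following statements.

**(K1)** [CY, JL1, JL3] $W>0$ a.s. if $\beta\le\beta_c$, and $W=0$ a.s. otherwise.

**(K2)** [JL2, §2] If $\beta\le\beta_c$, then $p\ge1+2/d$, and for $u\ge1$,
$$\mathbb P(W>u)\asymp\mathbb P_{\mathbf e_0}\big(\sup_k|\mu_k|_\infty>u\big)\asymp u^{-p}.$$
Moreover, $p$ is the threshold in $q$ for exponential growth of $\mathbb EW_n^q$. In particular $p<2$ if $\beta>\beta_0$.

**(K3)** [J2, Theorem 1.1; in this form JL4, §1.3] If $p>1+2/d$ and $q<p\wedge2$, then under $\mathbb P_{\mathbf e_0}$,
$$\|\mu_k(y)\|_q\le C(k+1)^{-d/2}e^{-|y|^2/C(k+1)}.$$

**(K4)** [JN, Theorem 1.2] If $p>1+2/d$, then $\sup_n\mathbb EW_n^{-s}<\infty$ for all $s>0$. The concentration hypothesis of that theorem holds for our noise by [Ch, Corollary 3.2].

The next lemma was proved for finitely supported noise in [J2]. A general version is announced in [JL4].

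**Lemma 2.1.** *If $\beta<\beta_c$, then $p>q_0:=1+2/d$.*

*Proof.* Take $\beta'\in(\beta,\beta_c)$ and $\omega'=e^{\beta'\xi}/m(\beta')$. For some $w>0$, the difference $\omega'-\omega$ has the sign of $\omega-w$. So, for strictly convex smooth $f$ of polynomial growth,
$$\mathbb Ef(\omega')-\mathbb Ef(\omega)>\mathbb E\big[(f'(\omega)-f'(w))(\omega'-\omega)\big]\ge0 .$$
The function $D_\omega(q,s)=s^{-2}(\|1+s(\omega-1)\|_q-1)$ is continuous on $(1,\infty)\times[0,1]$, with value $(q-1)v/2$ at $s=0$. The inequality above gives $D_\omega(q_0,\cdot)<D_{\omega'}(q_0,\cdot)$ on $[0,1]$. By compactness there are $1<q'<q_0<q$ such that
$$\|a+b\omega\|_q\le\|a+b\omega'\|_{q'}\qquad\text{for all }a,b\ge0 .$$
This inequality extends to multi-affine polynomials with nonnegative coefficients, by induction on the number of variables: apply it to the last variable, and exchange the two norms by Minkowski's inequality. Hence $\|W_n^\beta\|_q\le\|W_n^{\beta'}\|_{q'}$, which is bounded by (K2). ∎

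**Lemma 2.2.** *Let $\beta\le\beta_c$, $1<q<p\wedge2$ and $0<\theta<1$. There are $C,s<\infty$ such that, for all $b$, all $\ell\le n$ and all signed $\nu\in\ell^1$:*

*(a) $\|Z^b_n\|_q\le C\|b(S_n)\|_s$;*

*(b) $\|Z_n^b-\mathbb E[Z_n^b|\mathcal F_\ell]\|_q\le C\|W-W_\ell\|_q^\theta\,\|b(S_n)\|_s$;*

*(c) $\mathbb E|\langle\nu,Z^b_n-P^nb\rangle|^q\le C|b|_\infty^q\sum_{k<n}|P^k\nu|_q^q$;*

*(d) $\mathbb EW_n^{-1/s}\le C$.*

*Proof.* (a) Hölder's inequality gives $|Z^b_n|\le W_n^{1-1/s}(Z_n^{|b|^s})^{1/s}$. Apply it again under $\mathbb P$, with $s$ so large that $1/q-1/s>1/p$.

(b) Reveal the sites one at a time, in increasing time. The martingale differences of $Z_n^b$ are those of $W_n$, multiplied by the deterministic numbers $P^{n-k}b(y)$. Burkholder's inequality for martingale transforms therefore bounds the left side by $C|b|_\infty\|W-W_\ell\|_q$.

For general $b$, let $s_0$ be the exponent in (a), and normalize $\|b(S_n)\|_{s_0(j+1)}=1$. Split $b$ according to whether $|b|\le A$, and use (a) for the large part. This gives the bound $C(A\|W-W_\ell\|_q+A^{-j})$. Optimize over $A$ and take $j$ large.

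(c) Telescoping gives
$$\langle\nu,Z_n^b-P^nb\rangle=\sum_{k<n}\sum_yP^k\nu(y)\,(\omega_{k,y}-1)\,\bar Z^b_n(k,y).$$
The terms are martingale differences when sites are revealed in decreasing time. Apply the von Bahr–Esseen inequality $\mathbb E|\sum D_i|^q\le2\sum\mathbb E|D_i|^q$.

(d) We use overlap estimates in the style of [CSY]. Let $I_k=|\mu_k|_2^2/M_k^2\le1$, $A_n=\sum_{k<n}I_k$ and $X=M_{k+1}/M_k$. Conditionally on $\mathcal F_k$,
$$\mathbb E(X-1)^2=vI_k,\qquad\|X-1\|_4^2\le CI_k,\qquad\|X^{-1}\|_2\le C .$$
It follows that $\mathbb EX^{-1}=1+\mathbb E[(X-1)^2/X]\le1+CI_k$. Also $vI_k\le\|\sqrt X-1\|_2\|X-1\|_4\|\sqrt X+1\|_4$, so
$$\mathbb E\sqrt X=1-\tfrac12\mathbb E(\sqrt X-1)^2\le1-cI_k .$$
Thus $M_n^{-1}e^{-CA_n}$ and $M_n^{1/2}e^{cA_n}$ are supermartingales.

Since $\|M_\infty\|_q\le C|\mu|$ and $\mathbb EM_\infty=|\mu|$, we have $\inf_\mu\mathbb P_\mu(M_\infty>|\mu|/2)>0$. The second supermartingale then gives $\sup_\mu\mathbb P_\mu(A_\infty>K)<1$ for large $K$. By the strong Markov property, $A_\infty$ has an exponential tail. The first supermartingale and Hölder's inequality now give (d). ∎

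### Proof of Theorem 1

For the rest of the paper, put
$$n=t_\varepsilon,\qquad b=e^{\beta g(\varepsilon\,\cdot)},\qquad G_k=P^{n-k}b,\qquad U=Z_n^b/G_0,\qquad U_\ell=\mathbb E[U|\mathcal F_\ell].$$
By time reversal, the field $\beta f_\varepsilon(n,\cdot)-n\log(2d\,m(\beta))$ has the law of $\log G_0+\log U$. Since $g$ is Lipschitz and $S$ has Gaussian tails,
$$|\log G_k(y)-\log G_{k'}(y')|\le C\varepsilon\big(|y-y'|+|k-k'|^{1/2}\big).\tag{2.1}$$
The local central limit theorem with error $O(n^{-(d+2)/2})$ [LL, Chapter 2] gives, locally uniformly in $x$,
$$\beta^{-1}\log G_0(x_\varepsilon)=h(t,x)+O(\varepsilon).\tag{2.2}$$

Let $\beta\le\beta_c$. Since $U_\ell=Z_\ell^{G_\ell}/G_0$, Lemma 2.2 and (2.1) give
$$\|U\|_q\le C,\qquad\|U-U_\ell\|_q\le C\|W-W_\ell\|_q^\theta,\qquad\|U_\ell-W_\ell\|_q\le C\varepsilon\sqrt\ell .\tag{2.3}$$
These bounds are uniform in the starting point, and they also hold for shorter horizons.

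Normalize $b$ so that $G_0=1$ at the starting point. For $s>0$, Hölder's inequality and (2.1) give
$$U^{-s}\le W_n^{-s-1}Z_n^{b^{-s}},\qquad\mathbb EZ_n^{b^{-s}}\le C_s .\tag{2.4}$$
By Lemma 2.2(d), all moments of $\log U$ and $\log W_\ell$ are therefore uniformly bounded. In particular, $\eta_\beta=\mathbb E\log W$ is finite. Together with (2.3), the moment bounds give
$$\lim_{\ell\to\infty}\limsup_{\varepsilon\to0}\sup_y\|\log U(y)-\log W_\ell(y)\|_k=0 .$$
The field $\log W_\ell$ is stationary with finite range of dependence, so its averages over growing balls converge in $L^k$ to $\mathbb E\log W_\ell$. With (2.1) and (2.2), this proves the first claim.

If $\beta>\beta_c$, then $U^2\le W_nZ_n^{b^2}$ gives $\mathbb E\sqrt U\le C(\mathbb E\sqrt{W_n})^{1/2}\to0$. The spatial average of $\log U$ is at most twice the logarithm of the average of $\sqrt U$. This proves the second claim. ∎

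## 3. The exact tail

In this section $\beta_0<\beta\le\beta_c$, so $1<p<2$. Put
$$F(s)=e^{-s}-1+s\asymp s\wedge s^2,\qquad H(\mu)=\mathbb E_\mu F(M_\infty)=\mathbb EF(\langle\mu,W\rangle).$$
The function $H$ is increasing, convex and translation invariant. Hence $H(|\mu|_\infty\mathbf e_0)\le H(\mu)\le H(|\mu|\mathbf e_0)$, and (K2) gives
$$c|\mu|_\infty^p\le H(\mu)\le C|\mu|^p,\qquad|H(\mu)-H(\nu)|\le C(|\mu|+|\nu|)^{p-1}|\mu-\nu| .\tag{3.1}$$
The lower bound is asserted only for $|\mu|_\infty\le1$. For the last bound, use $H(\mu+\nu)-H(\mu)\le sH(\mu+\nu/s)$ with $\nu\ge0$ and $s=|\nu|/|\mu+\nu|$.

For every stopping time $\rho$, the Markov property gives
$$H(\mu)=\mathbb E_\mu[H(\mu_\rho);\rho<\infty]+\mathbb E_\mu[F(M_\infty);\rho=\infty].\tag{3.2}$$

Let $\mathcal K$ be the set of translation invariant functions $V$ on $\ell^1_+$ that satisfy the bounds (3.1) for all $\mu,\nu$, with the same constants, and also
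$$V(\mu)=\mathbb E_\mu[V(\mu_\rho);\rho<\infty]\quad\text{whenever }\mathbb E_\mu M_\rho^2<\infty .\tag{3.3}$$
This set is convex and invariant under the scalings $V_a(\mu)=a^{-p}V(a\mu)$. By Arzelà–Ascoli and dominated convergence, it is sequentially compact for pointwise convergence. Likewise, every sequence $a\to0$ has a subsequence along which $H_a$ converges. The limit lies in $\mathcal K$, because the last term of (3.2) contributes at most $a^{2-p}\mathbb EM_\rho^2$.

**Proposition 3.1.** *There is $V\in\mathcal K$, homogeneous of degree $p$, such that for every $\eta>0$,*
$$|H(\mu)-V(\mu)|\le\eta V(\mu)+C_\eta|\mu|^2\qquad\text{for all }\mu\in\ell^1_+ .$$

In particular, $\mathbb EF(aW)\sim V(\mathbf e_0)a^p$ as $a\to0$. Since $1<p<2$, this is equivalent to Theorem 3 by the Tauberian theorem [BGT, Theorem 8.1.6]. The uniformity in $\mu$ will be essential for Theorem 2.

The proposition is an infinite-dimensional analogue of Kesten's theorem for random matrix products [K]. We prove it by approximate regeneration and a Choquet–Deny argument.

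### 3.1 A profile that the chain can approach

For a probability vector $\psi$, let $\mathcal N_\eta$ be the set of $\mu$ such that $\mu/|\mu|$ is within $\ell^1$-distance $\eta$ of a translate of $\psi$.

**Lemma 3.2.** *There is a probability vector $\psi$ with the following properties.*

*(i) Given $\delta,\eta>0$, there are $k\ge1$ and $c>0$ such that $\mathbb P_\mu(\mu_k\in\mathcal N_\eta,\ M_k\ge|\mu|)\ge c$ whenever $|\mu|_\infty\ge\delta|\mu|>0$.*

*(ii) For all $s$ near $1$, the vector $s\psi$ lies in the $\ell^1$-support of the law of $\mu_2$ under $\mathbb P_\psi$.*

*Proof.* Choose $\kappa>0$ with $[1-2\kappa,1+2\kappa]\subset\operatorname{supp}\omega$. Let $A$ be the set of even sites of a large box centred at $0$. Put $w=1+\kappa1_A$ and $T\mu=P^2(w\mu)$.

The operator $T$ is self-adjoint and nonnegative on $\ell^2(w)$. It is a finite rank perturbation of $P^2$, so its essential spectrum lies in $[0,1]$. Its Rayleigh quotient at $1_A$ tends to $1+\kappa$ as the box grows. We can therefore fix the box so that $\lambda=\|T\|\in(1,1+\kappa]$ is an isolated eigenvalue.

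On odd sites $T=P^2$, and on even sites $T$ is irreducible. By Perron–Frobenius, $\lambda$ is simple, with an eigenfunction $\psi$ that is positive exactly on the even sites. Hence, in $\ell^2$ and uniformly over $|\mu|\le1$,
$$\lambda^{-k}T^k\mu\to c(\mu)\psi,\qquad c(\mu)\ge c\,\mu(0).$$
The identity $T^k=P^{2k}+\kappa\sum_{j=1}^kP^{2j}1_AT^{k-j}$ upgrades this to uniform convergence in $\ell^1$, because $A$ is finite and $\lambda>1$. In particular $\psi\in\ell^1$, and we normalize $|\psi|=1$.

(i) We may assume $|\mu|=1$ and $\mu(0)\ge\delta$. Write $\mu=\mu'+\mu''$, where $\mu'$ is the restriction to sites within graph distance $2k$ of $A$. Consider the weights at times before $2k$ and within distance $4k$ of $A$. Let $E$ be the event that they are within $\eta'$ of $w$ at even times, and within $\eta'$ of $1$ at odd times. This event has positive probability and does not depend on $\mu$.

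If $\eta'$ is small in terms of $k$, then $|\mu'_{2k}-T^k\mu'|\le1$ on $E$. Also $\mathbb E[\,|\mu''_{2k}|\mid E]\le2$, since the relevant paths avoid $A$. So $|\mu_{2k}-T^k\mu'|\le5$ with probability at least $\mathbb P(E)/2$. For large $k$, this proves (i) at time $2k$.

(ii) Weights $w$ at time $0$ and $s/\lambda$ at time $1$ map $\psi$ to $s\psi$. For $s$ near $1$, these values lie in $\operatorname{supp}\omega$. Prescribe them approximately on a large finite set. The remaining part of $\psi$ has small mass, and so does its image in conditional mean. Markov's inequality gives (ii). ∎

### 3.2 Stopped second moments

Call $\mu$ *localized* if $|\mu|_\infty\ge\delta|\mu|$. Let $\tau$ be the first $k\ge0$ at which $\mu_k$ is localized. The quadratic form below is adapted from the localization arguments of [CH, JL1].

**Lemma 3.3.** *(a) For all sufficiently small $\delta$, we have $\mathbb E_\mu M_\tau^2\le C|\mu|^2$.*

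*(b) If $|\mu|\le a$ and $\sigma=\inf\{k:M_k>a\}$, then $\mathbb E_\mu M_\sigma^2\le Ca^{2-p}|\mu|^p$.*

*Proof.* (a) The condition $\beta>\beta_0$ means that $v\sum_{j\ge1}P^{2j}(0,0)>1$. Choose $L$ with $c_0=v\sum_{j=1}^LP^{2j}(0,0)-1>0$, and let $Q(\mu)=\sum_{j=0}^{L-1}|P^j\mu|_2^2$. Then
$$\mathbb E_\mu Q(\mu_1)-Q(\mu)=|P^L\mu|_2^2+c_0|\mu|_2^2\ge c_0|\mu|_2^2 .$$
We may assume $\tau\ge1$. For an integer $J\ge1$, let $\rho=\tau\wedge J$ and $A=\mathbb E\sum_{k<\rho}|\mu_k|_2^2<\infty$. Then $\mathbb EM_\rho^2=|\mu|^2+vA$ and $c_0A\le L\,\mathbb E|\mu_\rho|_2^2$.

Since $\mu_{\rho-1}$ is not localized, for any $K$ we have
$$|\mu_\rho|_2^2\le K^2\delta M_{\rho-1}^2+\sum_{k<\rho}\sum_y\mu_k(y)^2\omega_{k,y}^21_{\{\omega_{k,y}>K\}} .$$
Doob's inequality now gives
$$c_0A/L\le4K^2\delta\,(|\mu|^2+vA)+\mathbb E[\omega^2;\omega>K]\,A .$$
Choose $K$ large and then $\delta$ small. This gives $A\le C|\mu|^2$. Let $J\to\infty$.

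(b) For $s\in[0,1]$ we have $\mathbb Ee^{-s(\omega-1)}\ge1+cs^2$. So for $|\nu|\le1$,
$$\mathbb E_\nu F(M_1)-F(|\nu|)=\mathbb E_\nu e^{-M_1}-e^{-|\nu|}\ge c|\nu|_2^2 .\tag{3.4}$$
By scaling, take $a=1$. Summing (3.4) up to $\sigma$ gives $\mathbb EM_\sigma^2\le CH(\mu)\le C|\mu|^p$. ∎

From now on, fix $\delta\le|\psi|_\infty/2$ for which (a) holds. Every element of $\mathcal N_\eta$ is then localized when $\eta\le\delta$.

### 3.3 Proof of Proposition 3.1

For $V\in\mathcal K$, any limit point of $L^{-1}\int_0^LV_{e^s}\,ds$ as $L\to\infty$ is a homogeneous element of $\mathcal K$. Let $V^\circ$ be one such element, multiplied by a constant so that $V^\circ(\psi)=1$.

**Step 1: approximate regeneration.** Fix $\eta\le\delta$, and take $k$ from Lemma 3.2(i). Let $\tau_1=\tau$, and let $\tau_{j+1}$ be the first localized time at or after $\tau_j+k$. By Lemma 3.3(a), $\mathbb EM_{\tau_j}^2\le C_{j,k}|\mu|^2$. Put
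$$b_j=\mathbb E_\mu\big[V^\circ(\mu_{\tau_j});\ \tau_j<\infty,\ \mu_{\tau_1},\dots,\mu_{\tau_j}\notin\mathcal N_\eta\big].$$
For localized $\nu$, Lemma 3.2(i) and (3.1) give $\mathbb E_\nu[V^\circ(\mu_k);\mu_k\in\mathcal N_\eta]\ge c_\eta V^\circ(\nu)$. By (3.3), it follows that $b_1\le V^\circ(\mu)$ and $b_{j+1}\le(1-c_\eta)b_j$.

Choose $J$ with $(1-c_\eta)^{J-1}\le\eta$. Let $\rho$ be the minimum of $\tau_J$ and the first $\tau_j$ at which the chain lies in $\mathcal N_\eta$. On $\{\rho<\infty\}$ the state $\mu_\rho$ is localized, so
$$\mathbb E_\mu M_\rho^2\le C_\eta|\mu|^2,\qquad\mathbb E_\mu[M_\rho^p;\rho<\infty]\le CV^\circ(\mu).\tag{3.5}$$
Use the Lipschitz bound in (3.1) when $\mu_\rho\in\mathcal N_\eta$, and the bound on $b_J$ otherwise. Then (3.3) and (3.2) give
$$\big|V(\mu)-\mathbb E_\mu[V(M_\rho\psi);\rho<\infty]\big|\le C\eta V^\circ(\mu)\qquad(V\in\mathcal K),\tag{3.6}$$
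$$\big|H(\mu)-\mathbb E_\mu[H(M_\rho\psi);\rho<\infty]\big|\le C\eta V^\circ(\mu)+C_\eta|\mu|^2 .\tag{3.7}$$
Here $C$ does not depend on $\eta$.

Letting $\eta\to0$ in (3.6) yields a comparison principle: *a linear combination of elements of $\mathcal K$ that is nonnegative on $\{s\psi:s>0\}$ is nonnegative everywhere.*

**Step 2: homogeneity.** Fix $a>0$. Let $V$ maximize $V_a(\psi)-V(\psi)$ over $\mathcal K$, and call the maximum $m$. By scale invariance of $\mathcal K$, the function $D=mV^\circ-V_a+V$ is nonnegative on the ray through $\psi$. It is therefore nonnegative everywhere.

Also $D(\psi)=0$ and $D(\mu)=\mathbb E_\mu D(\mu_2)$. By continuity and Lemma 3.2(ii), the set $\{s>0:D(s\psi)=0\}$ is both open and closed, so it is $(0,\infty)$. Hence $V_{a^j}(\psi)=V(\psi)+jm$ for all $j$. This sequence is bounded, so $m=0$.

Since $a$ was arbitrary, $s^{-p}V(s\psi)$ is constant in $s$ for every $V\in\mathcal K$.

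**Step 3: convergence.** Let $\theta(s)=s^{-p}H(s\psi)$, a bounded function. Step 2 applies to all limit points of $H_a$. Thus $\theta(as)-\theta(a)\to0$ as $a\to0$, locally uniformly in $s>0$. Since $0<p<2$,
$$\sup_{s>0}\frac{s^p|\theta(as)-\theta(a)|}{1+s^2}\to0 .\tag{3.8}$$
For $0\le\vartheta\le\sup\theta$, (3.6) and (3.7) give
$$|H(\mu)-\vartheta V^\circ(\mu)|\le C\eta V^\circ(\mu)+C_\eta|\mu|^2+\mathbb E_\mu\big[M_\rho^p\,|\theta(M_\rho)-\vartheta|;\rho<\infty\big].\tag{3.9}$$
Take $\vartheta=\theta(a)$, and use (3.5) and (3.8). Letting $a\to0$ and then $\eta\to0$, we obtain
$$e(a):=\sup_{|\mu|\ge a}\frac{|H(\mu)-\theta(a)V^\circ(\mu)|}{a^{p-2}|\mu|^2}\longrightarrow0 .$$

Now start the chain from $s\psi$ with $s\le a$, and stop it at the time $\sigma$ of Lemma 3.3(b). By (3.2) and (3.3),
$$s^p|\theta(s)-\theta(a)|\le\big(e(a)a^{p-2}+1\big)\mathbb EM_\sigma^2\le C\big(e(a)+a^{2-p}\big)s^p .$$
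So $\theta(a)$ converges to some $\theta_0$ as $a\to0$, and $\theta_0>0$ by (3.1).

Finally, $s^p|\theta(s)-\theta_0|\le\eta s^p+C_\eta s^2$ for all $s$. Inserting this in (3.9) and using (3.5) proves the proposition with $V=\theta_0V^\circ=\lim_{a\to0}H_a$. ∎

## 4. The intensity of the stable noise

From now on $\beta_0<\beta<\beta_c$. By Lemma 2.1 and (K2), $1+2/d<p<2$. The letter $q$ denotes a number in $(1+2/d,p)$, and $\alpha=d(q-1)/2>1$. We have $|P^k\mu|_q^q\le C(k+1)^{-\alpha}|\mu|^q$. By (K3) and convexity,
$$\mathbb E_\mu|\mu_k|_q^q\le C(k+1)^{-\alpha}|\mu|^q .\tag{4.1}$$

Let $\Gamma(s)=\mathbb Ee^{-s\omega}-e^{-s}$. Then $0\le\Gamma(s)\le C(s^2\wedge1)$ and $|\Gamma'(s)|\le C(s\wedge1)$.

Order $\mathbb Z^d$ lexicographically. Given one time layer $(\omega_y)$ of weights, let $\omega^x_y$ equal $\omega_y$ for $y\prec x$, $0$ for $y=x$, and $1$ for $y\succ x$. For finitely supported $\nu\ge0$, define, using the layer at time $0$,
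$$j_a(\nu)=a^{-p}\,\mathbb E\Big[\Gamma(a\bar W(0))\,e^{-a\langle\nu\omega^0,\bar W\rangle}\Big].$$
These functions are uniformly bounded, and they are decreasing and convex in $\nu$. Moreover, for $\eta\le1/2$,
$$|j_{a'}(\nu')-j_a(\nu)|\le C\eta\quad\text{if }|a'-a|\le\eta a\text{ and }|\nu'-\nu|\le\eta\nu\text{ pointwise}.\tag{4.2}$$
This follows from $s|\Gamma'(s)|\le CF(s)$, $se^{-s}\le1$ and $\mathbb EF(a\bar W)\le Ca^p$.

The field $\bar W$ has the law of $PW$, so
$$j_a(\nu)=\mathbb E\big[H_a(P(\omega_0\mathbf e_0+\nu\omega^0))-H_a(P(\mathbf e_0+\nu\omega^0))\big].$$
By Proposition 3.1, $j=\lim_{a\to0}j_a$ exists. We define $c_*$ as the decreasing limit
$$c_*=\lim_{m\to\infty}j(1_{B_m}).$$

**Proposition 4.1.** *We have $c_*>0$. Moreover, $j_a(1_{B_R})\to c_*$ whenever $a\to0$ and $R\to\infty$ with $R\le a^{-(2-p)/(4d)}$.*

*Proof.* **Step 1: nearly constant profiles.** Let $\nu_i\ge0$ be finitely supported, bounded by $K\ge1$, and pointwise convergent to $1$. Monotonicity and (4.2) give $\limsup j(\nu_i)\le c_*$. They also give $\limsup j_{a_i}(\nu_i)\le c_*$ whenever $a_i\to0$.

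For the lower bound, take balls $B_{m_i}\supset\operatorname{supp}\nu_i$, and write $1_{B_{m_i}}=s\nu_i+(1-s)\nu_i'$ with $s=1/(2K)$. Then $\nu'_i\ge0$ and $\nu_i'\to1$ pointwise. Convexity gives $c_*\le sj(\nu_i)+(1-s)j(\nu_i')$. Therefore $j(\nu_i)\to c_*$.

**Step 2: large balls.** Let $\mu=1_{B_L}$, $m_k=P^k\mu$ and $\nu_{k,x}=m_k(x+\cdot)/m_k(x)$. Expand $H(am_k)-H(am_{k+1})$ by switching on the weights of the first layer one at a time. By Lemma 2.2(c), $H(am_k)\to F(a|\mu|)$ as $k\to\infty$. Hence
$$a^{-p}\big(H(a\mu)-F(a|\mu|)\big)=\sum_{k,x}m_k(x)^p\,j_{am_k(x)}(\nu_{k,x}),\tag{4.3}$$
where terms with $m_k(x)=0$ are omitted.

The heat kernel bound gives
$$m_k(x)\le C(1+k/L^2)^{-d/2}e^{-|x|^2/C(k+L^2)} .\tag{4.4}$$
If $(k/L^2,x/L)\to(s,z)$ with $s>0$, then $m_k(x)\to\mathsf P_s1_{\{|\cdot|\le1\}}(z)$. Since $p>1+2/d$, it follows that $\Sigma_L:=\sum_{k,x}m_k(x)^p\asymp L^{d+2}$. Moreover, in the rescaled variables, the weights $m_k(x)^p/\Sigma_L$ converge to a probability measure with positive density on $(0,\infty)\times\mathbb R^d$.

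Let $a\to0$ in (4.3), and apply Step 1 on compact sets. This gives
$$V(1_{B_L})/\Sigma_L\to c_* .\tag{4.5}$$

**Step 3: the joint limit.** Take $L=R^2$. Then $a^{2-p}|\mu|^2\le C$. By Proposition 3.1 and (4.5), the weighted average of the numbers $j_{am_k(x)}(\nu_{k,x})$ in (4.3) tends to $c_*$. These numbers are bounded, and by Step 1 they are at most $c_*+o(1)$ uniformly on compact sets.

Given $\eta>0$, choose a small closed space-time ball on which $\mathsf P_s1_{\{|\cdot|\le1\}}>1-\eta$. It has positive limiting weight. On it, monotonicity and (4.2) give $j_{am_k(x)}(\nu_{k,x})\le j_a(1_{B_R})+C\eta$ for large $R$. Hence $\liminf j_a(1_{B_R})\ge c_*-C\eta$. The matching upper bound is in Step 1.

**Step 4: positivity.** We bound $\widetilde H(\mu)=\sum_{k,y}\mathbb E_\mu F(\mu_k(y))$ from above and below.

Start the chain from $a\mathbf e_0$, and count the localized times with mass in $(u,2u]$. By (K2), such a time exists with probability at most $C(a/u)^p$. At each such time, (3.4) shows that the bounded submartingale $e^{-M_k/2u}$ has conditional increment at least $c\delta^2$. So the expected count is at most $C(a/u)^p$.

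Starting from a localized state $\nu$, the expected contribution to $\widetilde H$ before the next localized time is at most $C(|\nu|^2\wedge|\nu|^q)$. The first bound uses $F(s)\le s^2$ and Lemma 3.3(a). The second uses $F(s)\le s^q$ and (4.1).

Since $q<p<2$, summing over dyadic $u$ gives $\widetilde H(a\mathbf e_0)\le Ca^p$. By convexity, $\widetilde H(\mu)\le C|\mu|^p$ for all $\mu$. Stopping at $\tau$ and using (3.3) improves this to
$$\widetilde H(\mu)\le C|\mu|^2+C\,\mathbb E_\mu[M_\tau^p;\tau<\infty]\le C|\mu|^2+CV(\mu).\tag{4.6}$$

For the lower bound, note that the operator $P\omega_{k-1}P\cdots\omega_0P$ has the same law as its transpose. Therefore
$$\widetilde H(aP\nu)=\sum_{k,x}\mathbb E_{P\mathbf e_0}F\big(a\langle\mu_k,\nu(x+\cdot)\rangle\big).$$
For small $a$, (K2) shows that some site reaches mass $1/a$ with probability at least $ca^p$. Apply Jensen's inequality conditionally at the first such time. This gives
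$$\widetilde H(aP\nu)\ge ca^p\sum_{k,x}F(P^k\nu(x)).$$
Compare with (4.6) and let $a\to0$. Since $V(\nu)\ge V(P\nu)$ by Jensen's inequality, we obtain $V(\nu)\ge c\sum_{k,x}F(P^k\nu(x))$. For $\nu=1_{B_L}$, the right side is at least $cL^{d+2}$. By (4.5), $c_*>0$. ∎

## 5. The stable limit for the partition function

We treat the two cases of Theorem 2 together.

- **Case (a).** Put $r=r_\varepsilon$, translate $x_\varepsilon$ to the origin, and let $\varphi=r^d1_{B_r}/\#B_r$. Put $\Phi(s,z)=\mathsf P_s\chi(z)$ for $0<s<\infty$.
- **Case (b).** Put $r=1/\varepsilon$ and assume $0\le\phi\not\equiv0$. Let $\varphi(y)$ be the average of $\phi$ over $\varepsilon(y+[0,1)^d)$. Put $\Phi(s,z)=e^{\beta h(t-s,z)}\mathsf P_s(\phi e^{-\beta h(t,\cdot)})(z)$ for $0<s<t$.

In both cases $0\le\varphi\le C1_{B_{Cr}}$. Normalize $b$ so that $G_0(0)=1$, which does not change $U$. By (2.1), $G_0\asymp1$ on $B_{Cr}$ and $G_k(y)\le Ce^{C\varepsilon|y|}$. Put
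$$N=r^{(d+2)/p}=r^{d-\gamma},\qquad\mu=\varphi/G_0,\qquad X=N^{-1}\langle\varphi,U-1\rangle .$$

**Proposition 5.1.** *For every $\lambda>0$, we have $\log\mathbb Ee^{-\lambda X}\to c_*\lambda^p\int\Phi^p$.*

*Proof.* Absorb $\lambda$ into $\varphi$ and $\Phi$.

**Step 1: rates.** Under $\mathbb P_{\mathbf e_0}$, Lemma 2.2(c), applied at time $\ell$, and (4.1) give
$$\mathbb E|W-W_\ell|^q\le C\sum_k\mathbb E|P^k\mu_\ell|_q^q\le C\sum_k(k\vee\ell)^{-\alpha}\le C\ell^{1-\alpha}.$$
As $q\uparrow p$, we have $(\alpha-1)/q\to\gamma/2$. By monotonicity of norms and (2.3), for each fixed $q<p$,
$$\|W-W_\ell\|_q+\|U-U_\ell\|_q\le\ell^{-\gamma/2+o(1)}.\tag{5.1}$$
Let $U(k,y)=Z^b_n(k,y)/G_k(y)$ and $c_1=(\gamma\wedge1)/3$. Taking $\ell=\lfloor r\rfloor$ in (2.3) and (5.1) gives
$$\|\bar U(k,y)-\bar W(k,y)\|_q\le C_qr^{-c_1}\qquad(k\le n-r).\tag{5.2}$$
The exponents in (5.1) and (5.2) do not depend on $q$. This lets us take $q$ as close to $p$ as needed.

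**Step 2: a product formula.** Put $a_k(y)=N^{-1}G_k(y)P^k\mu(y)$ for $k<n$. Since $\varepsilon^2(k+r^2)\le C$, the function $Na_k$ satisfies (4.4) with $L=r$. By the central limit theorem, $Na_k(y)\to\Phi(s,z)$ whenever $(k/r^2,y/r)\to(s,z)$ in the domain of $\Phi$. Hence
$$\sum_{k,y}a_k(y)^p\to\int\Phi^p,\qquad\sum_{k,y}a_k(y)^q\le CN^{p-q}.\tag{5.3}$$
Sites outside a large compact subset of that domain contribute arbitrarily little to the first sum.

Switch on the weights one at a time, in decreasing time and lexicographically within each layer. This gives
$$\mathbb Ee^{-X}=\prod_{k<n}\prod_x(1+\varrho_{k,x}),\qquad\varrho_{k,x}=\frac{\mathbb E[\Gamma(a\bar U(k,x))\,e^{-Y}]}{\mathbb E[e^{-a\bar U(k,x)-Y}]},\tag{5.4}$$
where $a=a_k(x)$ and $Y=\sum_ya_k(y)\,\omega^x_{k,y}\,\bar U(k,y)$.

Both $\bar U(k,x)$ and $Y$ are increasing functions of the weights. Bound $\Gamma$ by $CF$, and apply Harris's inequality to the numerator and the denominator. This gives
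$$0\le\varrho_{k,x}\le Ce^a\,\mathbb EF(a\bar U(k,x)).\tag{5.5}$$
Also,
$$\mathbb EF(a\bar U(k,x))\le Ca^p+Ca^q\|\bar U(k,x)-\bar W(k,x)\|_q^q .\tag{5.6}$$
The last terms in (5.6) sum to at most $CN^{p-q}(r^{-c_1}+r^{-1})$. Here we use (5.2) for $k\le n-r$, and (2.3) for the remaining $O(r)$ layers. This sum tends to $0$ when $q$ is close to $p$.

In view of (5.3), it now suffices to prove that
$$\varrho_{k,x}=(c_*+o(1))\,a^p\tag{5.7}$$
uniformly for $(k/r^2,x/r)$ in compact subsets of the domain of $\Phi$. On such sets, $a\asymp1/N$.

**Step 3: removing distant sites.** Let $\ell=\lfloor r^\kappa\rfloor$ and $R=3\ell$. Choose $\kappa>0$ so small that $R^d\le r^{c_1/2}$ and Proposition 4.1 applies, for large $r$. Fix an integer $m$.

Write $Y=Y_R^U+Y^{\rm far}$, where $Y^U_R$ contains the terms with $|y-x|\le R$. Put
$$T=e^{-Y^{\rm far}}\big/\,\mathbb Ee^{-Y^{\rm far}}.$$
All moments of $T$ are bounded. Indeed, Jensen's inequality gives
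$$\mathbb ET^s\le\mathbb E\exp\Big(-s\sum_{|y-x|>R}a_k(y)\,(U(k,y)-1)\Big).$$
The right side has a product formula like (5.4), starting at time $k$, with coefficients at most $s\,a_{k'}(y)$. It is therefore bounded, by (5.3), (5.5) and (5.6).

Let $\bar W^{(\ell)}(k,y)=\mathbb E[\bar W(k,y)|\mathcal F_{k+\ell+1}]$. Let $\Gamma_U,\Gamma_W,\Gamma_\ell$ be the values of $\Gamma$ at $a\bar U(k,x)$, $a\bar W(k,x)$ and $a\bar W^{(\ell)}(k,x)$. Define $Y_R^W,Y_m^W,Y_m^\ell$ like $Y_R^U$, with the indicated field and radius.

When $\ell\ge m$, the pair $(\Gamma_\ell,Y_m^\ell)$ is independent of $T$. The reason is that it depends only on sites within distance $2\ell$ of $x$ at times at most $k+\ell$, and paths contributing to $Y^{\rm far}$ cannot visit those sites.

We have $\Gamma(s)+|\Gamma'(s)|\le Cs^{q-1}$. So Hölder's inequality, (5.1) and (5.2) give
$$\begin{aligned}&\mathbb E|\Gamma_U-\Gamma_W|+\mathbb E|\Gamma_W-\Gamma_\ell|+\mathbb E\big[\Gamma_W|Y_R^U-Y_R^W|\big]+\mathbb E\big[\Gamma_W|Y_m^W-Y_m^\ell|\big]\\&\qquad\le C_ma^q\big(R^dr^{-c_1}+\ell^{-\gamma/3}\big)\le C_ma^{p+c}\end{aligned}\tag{5.8}$$
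for some $c>0$, if $q$ is close to $p$.

Next, $a_k(y)/a\to1$ uniformly for $|y-x|\le R$. By (4.2) and Proposition 4.1,
$$\mathbb E[\Gamma_We^{-Y_R^W}]=(c_*+o(1))a^p,\qquad\mathbb E[\Gamma_We^{-Y_m^W}]=(j(1_{B_m})+o(1))a^p .\tag{5.9}$$

Divide the numerator and denominator of $\varrho_{k,x}$ by $\mathbb Ee^{-Y^{\rm far}}$. By Cauchy–Schwarz, the denominator becomes $1+O((aR^d)^{1/2})=1+o(1)$. The numerator becomes
$$\mathbb E[\Gamma_Ue^{-Y_R^U}T]=\mathbb E[\Gamma_\ell e^{-Y_R^U}T]+o(a^p).$$
Here we used (5.8), the boundedness of $\Gamma$, and Hölder's inequality with a high moment of $T$.

By Cauchy–Schwarz, independence, (5.8) and (5.9),
$$\begin{aligned}\Big(\mathbb E\big[\Gamma_\ell\,|e^{-Y_R^U}-e^{-Y_m^\ell}|\,T\big]\Big)^2&\le\mathbb E\Gamma_\ell\cdot\mathbb ET^2\cdot\mathbb E\big[\Gamma_\ell\,|e^{-Y_R^U}-e^{-Y_m^\ell}|\big]\\&\le Ca^p\Big(\mathbb E\big[\Gamma_W(e^{-Y_m^W}-e^{-Y_R^W})\big]+o(a^p)\Big)\\&=Ca^{2p}\big(j(1_{B_m})-c_*+o(1)\big),\end{aligned}$$
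where $C$ does not depend on $m$. Finally, independence, (5.8) and (5.9) give
$$\mathbb E[\Gamma_\ell e^{-Y_m^\ell}T]=\mathbb E[\Gamma_\ell e^{-Y_m^\ell}]=(j(1_{B_m})+o(1))a^p .$$
Letting $\varepsilon\to0$ and then $m\to\infty$ proves (5.7). ∎

## 6. The logarithm, and proof of Theorem 2

The next proposition extends the equivalence in [JN] to non-flat initial data and to all averaging scales. Splitting the logarithm at an intermediate time follows [CSZ, LZ, JN].

**Proposition 6.1.** *$N^{-1}\langle\varphi,\log U-\mathbb E\log U\rangle-X\to0$ in $L^1$.*

*Proof.* Fix $\eta>0$ with $(1-\eta)p>1$, and an even integer $\ell\asymp r^{2-2\eta}$. Let $\Psi(s)=\log s-s$. We must show that $\langle\varphi,\Psi(U)-\mathbb E\Psi(U)\rangle=o(N)$ in $L^1$. Decompose
$$\Psi(U)=\mathcal E+\Psi(U_\ell)+(U_\ell^{-1}-1)(U-U_\ell),\qquad\mathcal E=\log\frac U{U_\ell}-\frac U{U_\ell}+1 .$$
The last term in the decomposition has mean zero.

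By (K4), (2.4) and Jensen's inequality, all negative moments of $U$ and $U_\ell$ are bounded. So $\Theta=1+\max_{B_{Cr}}U_\ell^{-1}$ satisfies $\|\Theta\|_s\le r^{o(1)}$ for every $s$. For the chain started from $\mu=\varphi/G_0$, (K3) gives
$$\|\mu_k(y)\|_q\le Ce^{-|y|^2/Cr^2}\qquad(k\le\ell).\tag{6.1}$$
Below, factors of $\Theta$ and negative powers of $U$ or $U_\ell$ are removed by Hölder's inequality, using an exponent between $q$ and $p$ for the other factor.

**First term.** We have $|\mathcal E|\le|U-U_\ell|^q(U\wedge U_\ell)^{-q}$. If $(1-\eta)q>1$, then (5.1) gives
$$\mathbb E|\mathcal E|\le r^{-(1-\eta)q\gamma+o(1)}=o(r^{-\gamma}).\tag{6.2}$$
The total contribution is $o(r^{d-\gamma})=o(N)$.

**Second term.** Resample the weight at $(k,y)$, where $k<\ell$, and mark the resampled quantities by a prime. Then $\langle\varphi,\Psi(U_\ell)\rangle$ changes by at most
$$(\Theta+\Theta')\,G_k(y)\;\mu_k(y)\;|\omega_{k,y}-\omega_{k,y}'|\;\mathbb E[\bar U(k,y)|\mathcal F_\ell].$$
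The last three factors are independent. Apply the von Bahr–Esseen inequality to the Doob martingale, and use (2.3) and (6.1). This gives
$$\mathbb E\big|\langle\varphi,\Psi(U_\ell)-\mathbb E\Psi(U_\ell)\rangle\big|^q\le\ell\,r^{d+o(1)}=r^{d+2-2\eta+o(1)}.$$
The right side is $o(N^q)$ for $q$ close to $p$.

**Third term.** With $w=\mu\,(U_\ell^{-1}-1)$, this term contributes $\langle w,Z_n^b-\mathbb E[Z_n^b|\mathcal F_\ell]\rangle$.

Keeping $w$ fixed, split $b=b\wedge A+(b-A)_+$, where $A=\exp((\log r)^{2/3})=r^{o(1)}$. By Lemma 2.2(a) and the Gaussian tails of $S_n$, the part $(b-A)_+$ contributes less than any negative power of $r$ in $L^1$.

Let $K(x,y)=Z_\ell^{\mathbf e_y}(x)$ and $\nu=\sum_xw(x)K(x,\cdot)$. Apply Lemma 2.2(c) to $b\wedge A$, conditionally on $\mathcal F_\ell$. It then suffices to prove
$$\sum_{k\ge0}\mathbb E|P^k\nu|_q^q\le r^{d+2-2\eta'+o(1)},\qquad\eta'=\frac\eta{d+2},\tag{6.3}$$
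and to take $q$ close to $p$.

Let $\ell'=r^{2-2\eta'}$. We have $|\nu|\le\Theta\mu_\ell$ pointwise. By (6.1), the terms with $k<\ell'$ contribute at most $\ell'r^{d+o(1)}$, as required.

For $k\ge\ell'$, write $\nu=\mu\,(1-W_\ell)+\nu'$, where
$$\nu'=\mu\,\frac{W_\ell-U_\ell}{U_\ell}+\sum_{x,y}w(x)K(x,y)(\mathbf e_y-\mathbf e_x).$$
Apply Lemma 2.2(c) to each coordinate of $P^k(\mu(1-W_\ell))$. This gives
$$\mathbb E|P^k(\mu(1-W_\ell))|_q^q\le C\ell\,|\mu|_q^q\,|P^k\mathbf e_0|_q^q\le C\ell r^dk^{-\alpha},$$
and the sum over $k$ is at most $C\ell r^d$.

Since $\ell$ is even, $K(x,y)$ vanishes unless $x$ and $y$ have the same parity. For such points, the standard gradient estimate [LL, Chapter 2] gives
$$|P^k(\mathbf e_y-\mathbf e_x)|_q\le C|y-x|\,k^{-1/2-\alpha/q}.$$
Therefore
$$|P^k\nu'|_q\le Ck^{-\alpha/q}\,\Theta\sum_{x\in B_{Cr}}\Big(|W_\ell(x)-U_\ell(x)|+\ell'^{-1/2}\sum_yK(x,y)|y-x|\Big).$$
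By (2.3) and Lemma 2.2(a), each summand has norm at most $C\sqrt{\ell/\ell'}$ in $L^{q'}$, for every $q'<p$. Hence
$$\sum_{k\ge\ell'}\mathbb E|P^k\nu'|_q^q\le r^{dq+o(1)}\,\ell'^{\,1-\alpha}\,(\ell/\ell')^{q/2}.$$
The exponent of $r$ here is $d+2+2\eta'(\alpha-1)-q(\eta-\eta')$. This is at most $d+2+d\eta'-\eta=d+2-2\eta'$, which proves (6.3). ∎

### Proof of Theorem 2

In both cases, the left side of the theorem has the law of $\beta^{-1}N^{-1}\langle\varphi,\log U-\mathbb E\log U\rangle$. By Proposition 6.1, it suffices to find the limit of $X/\beta$.

For finitely many nonnegative test functions, Proposition 5.1 gives convergence of the joint Laplace transforms on the positive orthant. The limits are the transforms of the stated stable integrals, after the change of variable $s\mapsto t-s$ in case (b).

This implies convergence in law. Indeed, tilt exponentially at an interior point of the orthant and apply the continuity theorem for moment generating functions. Undoing the tilt gives vague convergence, and the limit is a probability measure. Signed test functions are handled by writing $\phi=\phi_+-\phi_-$.

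It remains to justify the alternative centrings. Take $\ell$ as in Proposition 6.1. Since $\mathbb E[U/U_\ell]=1$, (6.2) gives $\mathbb E\log U-\mathbb E\log U_\ell=o(r^{-\gamma})$. The same argument applies to $W$ and $W_\ell$. Using the negative moments, we obtain, uniformly in the starting point,
$$|\mathbb E\log U-\eta_\beta|\le o(r^{-\gamma})+C\|U_\ell-W_\ell\|_q .\tag{6.4}$$

In case (a), (6.4) and (2.1)–(2.3) give
$$|\mathbb E\tilde f^{(\varepsilon)}(t,x)-h(t,x)|\le o(r^{-\gamma})+C\varepsilon r .$$
This is $o(r^{-\gamma})$ when $\varepsilon r^{1+\gamma}\to0$.

In case (b), suppose $\gamma<1$. The difference $D_k=U_k(y)-W_k(y)$ is a martingale in $k$. It is the partition function with terminal data $G_k/G_0(y)-1$, which has size $O(\varepsilon\sqrt k)$ in every $L^s$ of the walk. By Lemma 2.2(b) and (5.1),
$$\|D_{k'}-D_k\|_q\le C\varepsilon\,k^{(1-\gamma)/2+o(1)}\qquad(k\le k'\le2k).$$
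Summing over dyadic scales gives $\|D_\ell\|_q\le\varepsilon\,\ell^{(1-\gamma)/2+o(1)}=o(\varepsilon^\gamma)$. By (6.4) and (2.2), $\mathbb Ef^{(\varepsilon)}(t,\cdot)-h(t,\cdot)=o(\varepsilon^\gamma)$ locally uniformly.

Finally, $p<2$ implies $\gamma<(d-2)/2$, so $\gamma<1$ when $d=3$ or $4$. ∎
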